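\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ii}{{\bf i}}
\newcommand{\bj}{{\bf j}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\title{Almost global solutions to Hamiltonian Schr\"odinger equations on flat tori: stability with one derivative, instability with two}
\author{Claude}
\date{Autonomous unpublished manuscript}

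\begin{document}
\maketitle

\begin{abstract}
We study two classes of Hamiltonian Schr\"odinger equations with a convolution potential and with derivatives in the nonlinearity, on an arbitrary flat torus of dimension $d$. If the nonlinearity contains one derivative, we prove almost global stability in every dimension: for almost every potential, every $r_*$ and all large $p$, data of size $\varepsilon$ in $H^p$ give solutions that stay below $2\varepsilon$ for $|t|\le\varepsilon^{-r_*}$. If it contains two derivatives and $d\ge2$, this statement is false. We construct a smooth elliptic quasilinear equation such that, for almost every potential and every $p>2+d/2$, some data of size $\varepsilon$ in $H^p$ reach any prescribed size $K$ within time $C\varepsilon^{-2}\log(K/\varepsilon)$. The first proof combines a Birkhoff normal form with a polyhedral Sobolev norm. The second uses the capture of high frequency waves by moving resonances.
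\end{abstract}

\noindent{\bf Keywords.} Derivative nonlinear Schr\"odinger equations, quasilinear equations, long time stability, Birkhoff normal form, growth of Sobolev norms

\smallskip
\noindent{\bf AMS subject classifications.} 37K55, 37K45, 35Q55

\section{Introduction}

Let $\T=\R^d/\Gamma$ be a flat torus. We consider
\begin{equation}\label{nls}
\ii\psi_t=-\Delta\psi+V*\psi+\nabla_{\bar\psi}P(\psi),\qquad P(\psi)=\int_\T F(x,\psi,\nabla\psi)\,dx,
\end{equation}
where $F$ is real, smooth, and vanishes to order three at $(\psi,\nabla\psi)=0$. Call the origin \emph{almost globally stable} if, for every $r_*$ and all large $p$, solutions of small initial size $\varepsilon$ in $H^p$ exist and remain of size $O(\varepsilon)$ in $H^p$ for $|t|\le\varepsilon^{-r_*}$. We ask whether non resonance of the linear frequencies implies this property when $F$ depends on $\nabla\psi$.

Without derivatives the answer is positive. This goes back to Bourgain \cite{Bo} and to Bambusi and Gr\'ebert \cite{BG}. Bambusi, Feola and Montalto \cite{BFM} treat all flat tori. Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI} prove almost global existence for semilinear equations on compact manifolds.

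With derivatives, the theory is well developed on the circle. Yuan and Zhang \cite{YZ} treat a translation invariant derivative nonlinear Schr\"odinger (DNLS) equation. Zhang \cite{Z}, whose paper is our starting point, treats two Hamiltonian classes depending on $x$. Quasilinear equations on the circle are treated by Delort \cite{D1}, Berti and Delort \cite{BD}, Feola and Iandoli \cite{FI}, and Berti, Maspero and Murgante \cite{BMM}. Delort \cite{D2} also treats Klein--Gordon equations on spheres.

On tori of dimension $d\ge2$ the available results for such equations reach a fixed power of $\varepsilon$. Feola and Montalto \cite{FM} obtain the time $\varepsilon^{-2}$ for quadratic DNLS equations on generic tori. Feola, Gr\'ebert and Iandoli \cite{FGI} obtain $\varepsilon^{-4}$ for a quasilinear perturbation of the cubic equation with a convolution potential. For gravity-capillary waves on $\T^2$, Feola, Montalto and Murgante \cite{FMM} recently reached $\varepsilon^{-2}$, improving on Ionescu and Pusateri \cite{IP}. In the other direction, Cacchi\`o, Giuliani, Iandoli and Scandone \cite{CGIS} prove growth of Sobolev norms, with an exponential bound on the time, for a quasilinear equation without potential. That growth comes from the cubic resonances of \cite{CKSTT}, which a typical potential removes.

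In this paper we answer the question in every dimension. With one derivative in the nonlinearity, non resonance implies almost global stability (Theorem \ref{T1}). With two derivatives and $d\ge2$, it does not (Theorem \ref{T2}).

\medskip
The obstacle to Theorem \ref{T1} is the following. A monomial with two high modes $j,j'$ has a coefficient of size $|j|$, so it can be removed by a bounded transformation only if its divisor is comparable to $|j|$. For $d\ge2$ this fails whenever $j-j'$ is almost orthogonal to $j$. We get around this in two steps.

First step: we replace $|j|$ in the Sobolev weight by a polyhedral norm $\Lambda(j)$, close to $|j|$, which takes \emph{exactly} the same value on the two members of each such pair. The construction uses simultaneous Diophantine approximation, as does Lochak's proof \cite{Lo} of Nekhoroshev's theorem. Nekhoroshev's geometry of resonances was used for linear Schr\"odinger equations with unbounded perturbations by Bambusi, Langella and Montalto \cite{BLM}.

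Second step: we remove the other monomials. As in \cite{YZ,Z}, we divide only by divisors proportional to the largest index, and as in \cite{Z} we keep track of the decay of the coefficients in the momentum.

For Theorem \ref{T2} we linearize at a small periodic solution independent of $x$. A wave of very high frequency then follows the geodesics of a slowly varying metric. A resonance of this metric, however thin, can capture the wave, carry it along and release it. Two such passages change the frequency by a factor $1+c\varepsilon^2$ in each period. Capture into resonance is classical \cite{Ne,He}, and so is exponential acceleration through the failure of adiabatic invariance \cite{GRT,Tu}. Our task is to obtain a rate polynomial in $\varepsilon$ from resonances of width $O(\varepsilon^\infty)$. These can be placed in a term of $F$ that is flat at the origin, in the spirit of Douady's examples \cite{Do}. To follow the wave across the separatrix we use mixed states, whose Wigner measures are absolutely continuous; compare \cite{LP,FLP}.

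Section 2 states the results. Sections 3 to 5 construct the modified energy for Theorem \ref{T1}. Section 6, which is independent of them, studies the linear equation behind Theorem \ref{T2}. Both theorems are proved in Section 7. The Appendix contains a local existence lemma.

\section{Hamiltonian equations and main results}

\subsection{Hamiltonian equations}

Let $\Gamma^*=\{j\in\R^d: j\cdot\Gamma\subset2\pi\mathbb Z\}$, give $\T$ its probability Haar measure, and put $\jb j=(1+|j|^2)^{1/2}$. We identify $\psi=\sum_{j\in\Gamma^*}u_je^{\ii j\cdot x}$ with $u=(u_j)$ and write
\[
\|\psi\|_p^2=\sum_j\jb j^{2p}|u_j|^2,\qquad V*\psi=\sum_jV_ju_je^{\ii j\cdot x},\qquad \omega_j=|j|^2+V_j .
\]
The sequence $(V_j)$ is always real and bounded. Smoothness in $\psi\in\mathbb C$ is meant in the real sense.

\medskip
\noindent{\bf DNLS equations.} The density is affine in the gradient:
\begin{equation}\label{affine}
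F=F_0(x,\psi)+2\,{\rm Re}\sum_{l=1}^dF_l(x,\psi)\,\partial_l\psi .
\end{equation}
Here $F_0=O(|\psi|^3)$ is real, $F_l=O(|\psi|^2)$ is complex, and all are smooth on $\T\times\mathbb C$. Then (\ref{nls}) reads
\begin{equation}\label{dnls}
\ii\psi_t=-\Delta\psi+V*\psi+\ii\,b(x,\psi)\cdot\nabla\psi+f(x,\psi),
\end{equation}
where $b_l=2\,{\rm Im}\,\partial_{\bar\psi}F_l$ is real and $f=\partial_{\bar\psi}F_0-\sum_l(\partial_{x_l}\bar F_l)(x,\psi)$. Up to sign conventions, for $d=1$ this class contains the Type I equations of \cite{Z} with coefficients smooth in $x$.

\medskip
\noindent{\bf Quasilinear equations.} Let $g(x,\psi)\ge\frac12{\rm Id}$ be a smooth real symmetric matrix with $g(x,0)={\rm Id}$, and let $F=(g-{\rm Id})\nabla\psi\cdot\nabla\bar\psi$. Then (\ref{nls}) reads
\begin{equation}\label{qnls}
\ii\psi_t=-\dv\big(g(x,\psi)\nabla\psi\big)+V*\psi+\partial_{\bar\psi}g(x,\psi)\nabla\psi\cdot\nabla\bar\psi .
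\end{equation}

For a multi-index $\bj=((j_1,\sigma_1),\dots,(j_n,\sigma_n))\in(\Gamma^*\times\{\pm1\})^n$ with $n\ge3$, the momentum and the divisor are
\[
\cM=\sum_l\sigma_lj_l,\qquad \Omega=\sum_l\sigma_l\omega_{j_l}.
\]
Let $\mu_1\ge\dots\ge\mu_n$ be the numbers $\jb{j_l}$ in decreasing order. Call $\bj$ \emph{paired} if $\sum_{l:\,j_l=\pm j}\sigma_l=0$ for every $j\in\Gamma^*$.

\begin{Definition}\label{NR}
$V$ is \emph{non resonant} if for each $n\ge3$ there are $\gamma_n,\alpha_n>0$ such that $|\Omega|\ge\gamma_n\mu_1^{-\alpha_n}$ for every $\bj$ of length $n$ that is not paired.
\end{Definition}

For $m>0$, let $\Theta_m$ be the set of potentials $V_j=v_j\jb j^{-m}$, with the $v_j$ independent and uniform in $[-\frac12,\frac12]$. Define $\Theta_m^{\rm even}$ in the same way under the constraint $v_j=v_{-j}$. Almost every element of either set is non resonant (Lemma \ref{measure}).

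\subsection{Main results}

\begin{Theorem}\label{T1}
Let $d\ge1$, let $\T$ be any flat torus, let $F$ be as in (\ref{affine}) and let $V$ be non resonant. For every integer $r_*\ge1$ there is $p_*$, and for every $p\ge p_*$ there is $\varepsilon_*>0$, with the following property. If $\|\psi(0)\|_p\le\varepsilon<\varepsilon_*$, then the solution of (\ref{dnls}) exists in $H^p$ for $|t|\le\varepsilon^{-r_*}$, and
\[
\|\psi(t)\|_p<2\varepsilon\qquad\text{for all }|t|\le\varepsilon^{-r_*}.
\]
\end{Theorem}

\begin{Theorem}\label{T2}
Let $d\ge2$, let $\T$ be any flat torus and let $q\ge1$ be an integer. There is a smooth matrix $g={\rm Id}+O(|\psi|^q)$, $g\ge\frac12{\rm Id}$, with the following property. Suppose that $V_0\ne0$ and $V_j\to0$ as $|j|\to\infty$. Then there are $C,\varepsilon_0>0$ such that, for all $p>2+d/2$, $0<\varepsilon<\varepsilon_0$ and $K\ge2\varepsilon$, equation (\ref{qnls}) has a smooth solution between the times $0$ and $T$ with
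\[
\|\psi(0)\|_p\le\varepsilon,\qquad\|\psi(T)\|_p\ge K,\qquad |T|\le C\varepsilon^{-2q}\log(K/\varepsilon).
\]
The time $T$ has the sign of $V_0$.
\end{Theorem}

\begin{Remark}
Almost every $V$ in $\Theta_m$ or $\Theta_m^{\rm even}$ satisfies the hypotheses of both theorems. For $q=1$, Theorem \ref{T2} shows that the conclusion of Theorem \ref{T1} fails for every $r_*>2$, however large $p$ is. So no theorem covering all smooth quasilinear equations (\ref{nls}) can give $H^p$ stability beyond the order $\varepsilon^{-2}$. Taking $q$ large shows that a high order of vanishing does not restore almost global stability.
\end{Remark}

\begin{Remark}
The matrix $g$ that we construct depends on $x$ and is not analytic. Theorem \ref{T2} measures the data and the solution in the same norm. It does not assert blow-up, and it does not exclude longer bounds in weaker norms.
\end{Remark}

\section{Polynomials with unbounded coefficients}

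In Sections 3 to 5 we fix a non resonant $V$, an integer $r\ge3$ and $p\ge d+2$, and we put $\alpha=\max_{n\le r}\alpha_n$. Our objects depend on a large parameter $R$. Constants in $\lesssim$ may depend on $p,r,F,V,\Gamma$, but not on $R$. The letter $\nu$ denotes an exponent that is increased finitely many times and depends only on $d,r,\alpha$. In particular, \emph{$\nu$ does not depend on $p$}.

Put $u_j^{+1}=u_j$, $u_j^{-1}=\bar u_j$ and $u_\bj=\prod_lu_{j_l}^{\sigma_l}$. We consider real homogeneous polynomials $Q=\sum_\bj Q_\bj u_\bj$ with coefficients symmetric under permutations. The vector field and the Poisson bracket are
\[
(X_Q)_j=-\ii\,\partial_{\bar u_j}Q,\qquad \{Q,S\}=dQ[X_S]=-\ii\sum_j\big(\partial_{u_j}Q\,\partial_{\bar u_j}S-\partial_{\bar u_j}Q\,\partial_{u_j}S\big).
\]
For real weights $w_j$,
\begin{equation}\label{diag}
\Big\{\sum_jw_j|u_j|^2,\,Q\Big\}_\bj=\ii\Big(\sum_l\sigma_lw_{j_l}\Big)Q_\bj .
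\end{equation}

\begin{Definition}
Let $a,b\ge0$. A homogeneous polynomial $Q$ of degree at least three has \emph{type $(a,b)$} if, for every $s\ge0$,
\[
|Q_\bj|\le C_sR^\nu\mu_1^a\mu_3^b\jb\cM^{-s},
\]
with $C_s$ independent of $R$ and $\nu$ independent of $s$.
\end{Definition}

Let $P_n$ be the Taylor term of degree $n$ of $P$, for $F$ as in (\ref{affine}). Its coefficients are sums of Fourier coefficients of smooth functions at $-\cM$, each multiplied by at most one component of one $j_l$. So $P_n$ has type $(1,0)$.

\begin{Lemma}\label{bracket}
If $Q$ and $S$ have types $(a,b)$ and $(a',b')$, then $\{Q,S\}$ has type $(a+a',b+b')$.
\end{Lemma}

\begin{proof}
The coefficient $\{Q,S\}_\bj$ is a linear combination of boundedly many sums $\sum_kQ_{\bj',(k,\sigma)}S_{\bj'',(k,-\sigma)}$, where $(\bj',\bj'')$ is a splitting of $\bj$. The momenta $\cM',\cM''$ of the two factors add up to $\cM$. The largest index $j''$ of $\bj''$ satisfies $\jb k\lesssim\jb{\cM''}\jb{j''}$. Replacing $k$ by $j''$ turns $(\bj',k)$ into a part of $\bj$. Hence $\mu_l(\bj',k)\lesssim\jb{\cM''}\mu_l(\bj)$ for all $l$, and symmetrically for the other factor. Finally, $\sum_k\jb{\cM'}^{-s-d-1}\jb{\cM''}^{-s}\lesssim\jb\cM^{-s}$.
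\end{proof}

We have $\sum_j|v_j|\lesssim\|v\|_d$. Applying Young's inequality for each value of $\cM$ therefore gives
\begin{equation}\label{young}
\sum_{\jb{j_1}\ge\dots\ge\jb{j_n}}\frac{\mu_1^{a_1}\mu_2^{a_2}\mu_3^{a_3}}{\jb\cM^{d+1}}\prod_l|v^l_{j_l}|
\lesssim\|v^1\|_{a_1}\|v^2\|_{a_2}\|v^3\|_{a_3+d}\prod_{l\ge4}\|v^l\|_d .
\end{equation}
Since $\mu_2\le\mu_1\lesssim\jb\cM\mu_2$, powers can be moved between $\mu_1$ and $\mu_2$ at the cost of powers of $\jb\cM$.

\begin{Lemma}\label{est}
Let $Q$ and $S$ have degrees $n$ and $n'$.
\begin{itemize}
\item[(i)] If $Q$ has type $(2p-1,1)$, then $|dQ(u)[v]|\lesssim R^\nu\|u\|_p^{n-1}\|v\|_{p-1}$. In particular $|Q(u)|\lesssim R^\nu\|u\|_p^n$.
\item[(ii)] If $S$ has type $(0,0)$ and $|Q(u)|\le B\|u\|_p^n$ for all $u$, then $|\{Q,S\}(u)|\lesssim BR^\nu\|u\|_p^{n+n'-2}$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Use (\ref{young}) with $(a_1,a_2,a_3)=(p-1,p,1)$ if $v$ carries the largest index, and with $(p,p-1,1)$ otherwise. Recall that $d+1\le p-1$.

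(ii) Every index of a multi-index is $\lesssim\jb\cM$ times the largest of the others. So Young's inequality gives $\|X_S(u)\|_p\lesssim R^\nu\|u\|_p^{n'-1}$. By polarization, $|dQ(u)[v]|\lesssim B\|u\|_p^{n-1}\|v\|_p$.
\end{proof}

\section{A polyhedral Sobolev norm $\cN$ and the estimate of $\{\cN,Q\}$}

\begin{Lemma}\label{poly}
For every large $R$ there is a norm $\Lambda$ on $\R^d$, with $|\xi|\le\Lambda(\xi)\le(1+R^{-1})|\xi|$, such that $\Lambda(j)=\Lambda(j')$ whenever $j,j'\in\Gamma^*$ satisfy
\[
|j-j'|\le R,\qquad|j|\ge R^{d+3},\qquad\big||j|^2-|j'|^2\big|\le R^{-d-3}|j| .
\]
\end{Lemma}

\begin{proof}
Let $\Gamma'=\Gamma/2\pi$, so that $k\cdot y\in\mathbb Z$ for $k\in\Gamma^*$ and $y\in\Gamma'$. Let $\delta=1/(2R)$ and let $e$ be a unit vector. By the pigeonhole principle there are $y\in\Gamma'$ and an integer $1\le l\le CR^d$ with $|le-y|\le\delta$, where $C$ depends only on $\Gamma$. This $y$ lies in the finite symmetric set
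\[
Y=\{y\in\Gamma':\ \tfrac12\le|y|\le M\},\qquad M=CR^d+1 .
\]
It satisfies $y\cdot e>0$ and ${\rm dist}(y,\R e)\le\delta$. These two conditions together are equivalent to $y\cdot e\ge(|y|^2-\delta^2)^{1/2}$. Define
\[
\Lambda(\xi)=\max_{y\in Y}\frac{y\cdot\xi}{(|y|^2-\delta^2)^{1/2}} .
\]
Then $1\le\Lambda(e)\le(1-4\delta^2)^{-1/2}\le1+R^{-1}$, and $\Lambda$ is a norm.

Since $\Lambda(e)\ge1$, \emph{every} $y$ that attains the maximum at $e$ has ${\rm dist}(y,\R e)\le\delta$. For such a $y$, and for $k\in\Gamma^*$ with $|k|\le R$, we get $|k\cdot y|\le M|k\cdot e|+\frac12$. As $k\cdot y$ is an integer, it vanishes if $|k\cdot e|<1/(2M)$.

Now let $k=j-j'$ and $\xi=j-tk$ with $0\le t\le1$. Then $2k\cdot\xi=|j|^2-|j'|^2+(1-2t)|k|^2$. Hence $|k\cdot\xi|\le R^{-d-1}|j|<|\xi|/(2M)$ for large $R$. The function $t\mapsto\Lambda(j-tk)$ is a maximum of finitely many affine functions, and those that attain the maximum have slope zero. So it is constant on $[0,1]$.
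\end{proof}

Put
\[
w_j=(1+\Lambda(j)^2)^p,\qquad \cN(u)=\sum_jw_j|u_j|^2,\qquad N=R^{d+6}.
\]
Then $w$ is even and $|\cN(u)-\|u\|_p^2|\lesssim R^{-1}\|u\|_p^2$. The function $(1+\Lambda^2)^{1/2}$ is $2$-Lipschitz for all $R$.

\begin{Definition}
A multi-index is \emph{resonant} if $|\Omega|<N^{-\alpha-2}\mu_1$.
\end{Definition}

\begin{Proposition}[Homological equation]\label{hom}
Let $Q$ have type $(1,0)$ and degree $n\le r$. Let $Z$ be the sum of its resonant monomials. Let $S_\bj=\ii Q_\bj/\Omega$ if $\bj$ is not resonant, and $S_\bj=0$ otherwise. With $H_0=\sum_j\omega_j|u_j|^2$ we have $\{H_0,S\}+Q=Z$, and:
\begin{itemize}
\item[(i)] $S$ has type $(0,0)$ and $\{\cN,S\}$ has type $(2p-1,1)$;
\item[(ii)] $|\{\cN,Z\}(u)|\lesssim R^{\nu-p}\|u\|_p^n$.
\end{itemize}
\end{Proposition}

\begin{proof}
The identity follows from (\ref{diag}), and the type of $S$ from the definition of resonance. Order $\bj$ so that $\jb{j_l}=\mu_l$, and put $D=\sum_l\sigma_lw_{j_l}$. We claim that
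\begin{equation}\label{alt}
|D|\lesssim\mu_1^{2p-1}\mu_3\jb\cM\qquad\text{or}\qquad|\Omega|\ge\mu_1^2/2 .
\end{equation}
If $\sigma_1=-\sigma_2$, then $|j_1-j_2|\lesssim\mu_3\jb\cM$, and the Lipschitz bound gives the first alternative. If $\sigma_1=\sigma_2$, then $|\Omega|\ge\mu_1^2-C\mu_3^2$. So either the second alternative holds, or $\mu_3\gtrsim\mu_1$ and the first is trivial.

In the second alternative $|S_\bj|\lesssim R^\nu\mu_1^{-1}\jb\cM^{-s}$, while always $|D|\lesssim\mu_1^{2p}$. Since $\{\cN,S\}_\bj=\ii DS_\bj$, statement (i) follows in both cases.

For (ii), by (\ref{young}) with $(a_1,a_2,a_3)=(p,p,p-d)$, it is enough to prove that every resonant $\bj$ satisfies
\begin{equation}\label{gain}
\mu_1|D|\lesssim R^{d+1-p}\mu_1^{2p}\big(\mu_3\jb\cM\big)^{p-d}.
\end{equation}

\emph{Case 1: $\mu_3\jb\cM>R/r$.} A resonant $\bj$ satisfies the first alternative in (\ref{alt}), and this gives (\ref{gain}).

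\emph{Case 2: $\mu_1\le N$.} For large $R$ we have $|\Omega|<N^{-\alpha-1}\le\gamma_n\mu_1^{-\alpha_n}$. So $\bj$ is paired and $D=0$.

\emph{Case 3: $\mu_3\jb\cM\le R/r$ and $\mu_1>N$.} Here $\sigma_1=-\sigma_2$, since otherwise $|\Omega|\ge\mu_1^2/2$. Thus $|j_1-j_2|\le R$ and
\[
\big||j_1|^2-|j_2|^2\big|\le|\Omega|+CR^2\lesssim R^{-d-4}|j_1| .
\]
Lemma \ref{poly} gives $w_{j_1}=w_{j_2}$. Hence $\mu_1|D|\lesssim\mu_1R^{2p}\le\mu_1^{2p}N^{1-2p}R^{2p}\le R^{-p}\mu_1^{2p}$.
\end{proof}

The next lemma is the usual energy estimate, with a constant independent of $R$.

\begin{Lemma}\label{transport}
For a real vector field $b\in H^p$, $|d\cN(\psi)[b\cdot\nabla\psi]|\lesssim\|b\|_p\|\psi\|_p^2$.
\end{Lemma}

\begin{proof}
Let $A$ be the Fourier multiplier $w_j^{1/2}$. The quantity to be bounded equals
\[
2\,{\rm Re}\,\jb{[A,b]\cdot\nabla\psi,A\psi}-\int_\T(\dv b)|A\psi|^2dx .
\]
We have $|w_j^{1/2}-w_{j'}^{1/2}|\lesssim|j-j'|\big(\jb{j'}^{p-1}+\jb{j-j'}^{p-1}\big)$. Young's inequality then gives $\|[A,b]\cdot\nabla\psi\|_0\lesssim\|b\|_p\|\psi\|_p$.
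\end{proof}

\section{Birkhoff normal form and non resonant condition}

\subsection{Non resonant potentials}

\begin{Lemma}\label{measure}
Almost every $V$ in $\Theta_m$ or in $\Theta_m^{\rm even}$ is non resonant, with $\alpha_n=m+nd+1$.
\end{Lemma}

\begin{proof}
If $\bj$ is not paired, then $\Omega$ is an affine function of one of the independent variables $v_j$, with slope at least $\mu_1^{-m}$ in modulus. So the event $|\Omega|<\gamma\mu_1^{-\alpha_n}$ has probability at most $2\gamma\mu_1^{-nd-1}$. The sum over all $\bj$ of length $n$ is at most $C_n\gamma$. Let $\gamma\to0$.
\end{proof}

\subsection{Normal form and modified energy}

We use the normal form only as an identity between formal series, so no flow has to be constructed.

\begin{Theorem}\label{T3}
Let $H^{(r)}=H_0+P_3+\dots+P_r$. There are polynomials $I_n$ of degree $n$ and type $(2p-1,1)$ such that $I=\cN+I_3+\dots+I_r$ satisfies, for smooth $u$ with $\|u\|_p\le1$,
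\[
|\{I,H^{(r)}\}(u)|\lesssim R^\nu\big(R^{-p}\|u\|_p^3+\|u\|_p^{r+1}\big).
\]
\end{Theorem}

\begin{proof}
Consider sums of a diagonal quadratic form with polynomially bounded weights and of polynomials of any type. By (\ref{diag}) and Lemma \ref{bracket} they form a Lie algebra. We work modulo the ideal of terms of degree greater than $r$. If $S$ has degree at least three, then ${\rm ad}_S=\{\cdot,S\}$ is a nilpotent derivation, so $\exp({\rm ad}_S)$ is an automorphism.

For $n=3,\dots,r$ in turn, apply Proposition \ref{hom} to the term $Q_n$ of degree $n$ of the current Hamiltonian. This gives $S_n$ and $Z_n$. Then apply $\exp({\rm ad}_{S_n})$ to the Hamiltonian. This leaves lower degrees unchanged and replaces $Q_n$ by $Z_n$. All terms other than $H_0$ keep type $(1,0)$, by Lemma \ref{bracket} and because $\{H_0,S_n\}=Z_n-Q_n$. We obtain
\[
\mathcal TH^{(r)}=H_0+Z_3+\dots+Z_r,\qquad\mathcal T=\exp({\rm ad}_{S_r})\cdots\exp({\rm ad}_{S_3}).
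\]

Let $I$ be $\mathcal T^{-1}\cN$ truncated at degree $r$. Each term of $I-\cN$ arises from some $\{\cN,S_n\}$ by further brackets with the $S_l$, so it has type $(2p-1,1)$. Since $\{\cN,H_0\}=0$, the part of $\{I,H^{(r)}\}$ of degree at most $r$ equals that of $\mathcal T^{-1}\sum_n\{\cN,Z_n\}$. By Proposition \ref{hom}(ii) and Lemma \ref{est}(ii), it is $\lesssim R^{\nu-p}\|u\|_p^3$.

The rest of $\{I,H^{(r)}\}$ is the sum of the terms $dI_n[X_{P_l}]$ with $n+l-2>r$. By (\ref{dnls}), $\|X_{P_l}(u)\|_{p-1}\lesssim\|u\|_p^{l-1}$. So Lemma \ref{est}(i) bounds these terms by $CR^\nu\|u\|_p^{r+1}$.
\end{proof}

\section{Transport by a moving resonance}

The notation of Sections 3 to 5 is not used in this section.

\subsection{A family of periodic metrics}

Choose independent vectors $k,k'\in\Gamma^*$. Choose orthonormal coordinates in which they lie in the plane of the first two coordinates, with $k=(0,|k|)$ and $k'=(-c_1,c_2)$, $c_1>0$. Functions with spectrum in $\mathbb Zk+\mathbb Zk'$ are functions on a flat two dimensional torus $\T_2$, on which we work in this section.

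For a large integer $n$, define small positive numbers $\theta$, $\beta_*$, $\kappa$ by
\begin{equation}\label{param}
\tan\theta=\frac{c_1}{n|k|+c_2},\qquad\beta_*=e^{-n},\qquad\frac{\kappa}{\sqrt{1-\kappa^2}}=\tan\theta-\beta_* .
\end{equation}
Thus $\kappa\sim\theta\sim c_1/(n|k|)$. Put
\begin{align*}
e_1&=(1,0),&e_1'&=(0,1),&k_1&=k,&I_1&=[-\tfrac{2\pi}3,\tfrac\pi6],\\
e_2&=(\cos\theta,\sin\theta),&e_2'&=(\sin\theta,-\cos\theta),&k_2&=-(nk+k'),&I_2&=[\tfrac\pi3,\tfrac{7\pi}6].
\end{align*}
Then $k_i=|k_i|e_i'$, and
\begin{equation}\label{cycle}
e_2=\cos\theta\,(e_1+\tan\theta\,e_1'),\qquad e_1=\cos\theta\,(e_2+\tan\theta\,e_2').
\end{equation}
The main part of the metric is
\[
G(\tau)={\rm Id}+\kappa\begin{pmatrix}\cos\tau&\sin\tau\\ \sin\tau&-\cos\tau\end{pmatrix}.
\]
For $\xi=\eta(e_i+ze_i')$, completing the square gives
\[
G(\tau)\xi\cdot\xi=\eta^2\Big(\frac{1-\kappa^2}{m_i(\tau)}+m_i(\tau)\big(z-a_i(\tau)\big)^2\Big),
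\]
where
\[
m_1=1-\kappa\cos\tau,\quad a_1=-\frac{\kappa\sin\tau}{m_1},\quad m_2(\tau)=m_1(\tau-2\theta),\quad a_2(\tau)=-a_1(\tau-2\theta).
\]
We have $a_1'=-\kappa(\cos\tau-\kappa)/m_1^2$. So on $I_i$ the function $a_i$ first increases to its maximum $\tan\theta-\beta_*$, at a time $\tau_c$. It then decreases, and passes through $-\beta_*$ at a time $\tau_r$. As $n\to\infty$, the pair $(\tau_c,\tau_r)$ tends to $(-\frac\pi2,0)$ if $i=1$ and to $(\frac\pi2,\pi)$ if $i=2$. These will be the times of capture and release.

Fix an even smooth $\chi\ge0$ with support $[-\frac32,\frac32]$, $\chi(1)=1$, and $\chi'<0$ on $(0,\frac32)$. With $\bar\tau=(\tau_c+\tau_r)/2$, let
\[
\beta_i(\tau)=\beta_*\,\chi\Big(\frac{\tau-\bar\tau}{\tau_r-\bar\tau}\Big),\qquad y_\pm=a_i\pm\beta_i .
\]
For large $n$, $\beta_i$ is supported in the interior of $I_i$, and the following hold on $I_i$.
\begin{description}
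\item[(C)] $y_+$ is increasing up to $\tau_c$, and $y_+(\tau_c)=\tan\theta$. Near $\tau_c$ we have $\beta_i'>0$ and $y_+'>0>y_-'$.
\item[(R)] $y_+$ and $y_-$ are decreasing after $\bar\tau$, and $y_+(\tau_r)=0$.
\end{description}
For (C) we used $a_i'(\tau_c)=0$. For (R) we used that $-a_i'\gtrsim\kappa\gg\beta_*$ after $\bar\tau$.

Extend $\beta_i$ with period $2\pi$. Let $W(\varphi)=\frac{\pi^2}4\sin^2\frac\varphi2$, so that $\sqrt W$ has mean one. Define
\begin{equation}\label{Bn}
B_n(\tau,x)=\sum_{i=1,2}m_i(\tau)\beta_i(\tau)^2\,W(k_i\cdot x)\,e_i\otimes e_i,\qquad L(\tau)=-\dv\big((G-B_n)\nabla\,\cdot\,\big).
\end{equation}
Each derivative of $B_n$ is bounded by a power of $n$ times $e^{-2n}$.

Fix a real $c\ne0$. Let $U$ and $U_V$ be the unitary propagators of
\[
\ii c\,\partial_\tau v=L(\tau)v\qquad\text{and}\qquad\ii c\,\partial_\tau v=L(\tau)v+V*v .
\]
Write $\phi_j=e^{\ii j\cdot x}$, $D=-\ii\nabla$ and $\tau_0=-2\pi/3$. The aim of this section is the following statement.

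\begin{Proposition}\label{linear}
Let $n$ be large, depending only on $k,k'$, and assume $V_j\to0$. Let $\ell\ge1$ be an integer and $\lambda=\cos^{2\ell}\theta$. For every small $h>0$ there are a frequency $j$ with $|j|\ge1/(2h)$, and a trigonometric polynomial $v_0$ with frequencies of modulus at most $2\lambda/h$, such that
\[
\|v_0\|_0=1,\qquad|\jb{U_V(\tau_0,\tau_0+2\pi\ell)v_0,\phi_j}|\ge\tfrac12 .
\]
\end{Proposition}

From now on $n$, $\ell$ and $c$ are fixed, and only $h$ tends to zero.

\subsection{Capture and release}

For a disc $\mathcal B\subset\R^2$, put
\[
\varrho_h(\tau)=U(\tau,\tau_0)\,1_{\mathcal B}(hD)\,U(\tau,\tau_0)^*,\qquad\nu_h(\tau)=h^2\sum_j\jb{\varrho_h(\tau)\phi_j,\phi_j}\,\delta_{hj}.
\]
Then $\varrho_h(\tau)$ is an orthogonal projection of rank $O(h^{-2})$. The mass of $\nu_h(\tau)$ is independent of $\tau$ and converges to a number $M>0$. Along solutions, $\frac d{d\tau}\jb{Lv,v}=\jb{L'v,v}=O(\jb{Lv,v})$. Therefore
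\begin{equation}\label{tight}
\int|\xi|^2\,d\nu_h(\tau)\le C\quad\text{for bounded }\tau,\text{ uniformly in }h\le1.
\end{equation}
We say that $\nu_h(\tau)$ \emph{concentrates} in a set if the mass of the complement tends to zero with $h$.

\begin{Lemma}\label{transfer}
Let $i\in\{1,2\}$ and $\eta_0>0$, and let $\mathcal B^+$ be a neighborhood of $\eta_0e_i$. There is a neighborhood $\mathcal B^-$ of $\eta_0(e_i+\tan\theta\,e_i')$ such that the following holds for every disc $\mathcal B$ and every integer $l$. If $\nu_h$ concentrates in $\mathcal B^-$ at the left endpoint of $I_i+2\pi l$, then it concentrates in $\mathcal B^+$ at the right endpoint.
\end{Lemma}

\begin{proof}
We drop the index $i$ and the shift $2\pi l$. Choose $\tau_1<\tau_c<\tau_2$ close to $\tau_c$, so that the last assertion of (C) holds near $[\tau_1,\tau_2]$. Put $\tau_3=2\bar\tau-\tau_2$ and $\tau_4=2\bar\tau-\tau_1$. Then
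\[
\tau_3<\tau_r<\tau_4,\qquad\beta(\tau_3)=\beta(\tau_2),\qquad\beta(\tau_4)=\beta(\tau_1).
\]
By (C) and (R) we can choose these times, and then $0<\delta<\eta_0$, so that in the coordinates $(\eta,z)$
\begin{gather}
Z_0:=[\tan\theta-\delta,\tan\theta+\delta]\subset\big(y_+(\tau_1),y_+(\tau_2)\big),\label{in}\\
\{|\eta-\eta_0|\le\delta,\ y_+(\tau_4)\le z\le y_+(\tau_3)\}\subset{\rm int}\,\mathcal B^+ .\label{out}
\end{gather}
Let $\mathcal B^-=\{|\eta-\eta_0|\le\delta,\ z\in Z_0\}$.

\medskip
\noindent\emph{Step 1: the limit density.} Let $\Op_h$ be the Weyl quantization on $\T_2$, defined by $\jb{\Op_h(A)\phi_{j'},\phi_j}=\hat A(j-j',h(j+j')/2)$. Since $e\cdot k=0$, on $I$ we have exactly $h^2L=\Op_h(\cH)$ with $\cH=(G-B_n)\xi\cdot\xi$. With $\varphi=k\cdot x$,
\[
\cH=\eta^2\Big(\frac{1-\kappa^2}m+mE\Big),\qquad E=(z-a(\tau))^2-\beta(\tau)^2W(\varphi).
\]
Let $X_\cH=\partial_\xi\cH\cdot\partial_x-\partial_x\cH\cdot\partial_\xi$. We use three standard facts about symbols $A\in C_c^\infty$ (see \cite[Chapters 4 and 5]{Zw}). The operators $\Op_h(A)$ are uniformly bounded. If $A\ge0$, then $\Op_h(A)\ge-Ch$. Finally, in operator norm,
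\begin{equation}\label{weyl}
\ii[L,\Op_h(A)]=h^{-1}\Op_h(X_\cH A)+O(h).
\end{equation}

By the first two facts, any sequence $h\to0$ has a subsequence along which
\[
A\mapsto\int_Ih^2\Tr\big(\varrho_h(\tau)\Op_h(A(\tau))\big)\,d\tau,\qquad A\in C_c^\infty({\rm int}\,I\times\T_2\times\R^2),
\]
converges to a nonnegative measure. It is enough to prove the lemma along such a subsequence. The Hilbert--Schmidt norms satisfy $h\|\varrho_h\|_{HS}\le C$ and, by Riemann sums, $h\|\Op_h(A(\tau))\|_{HS}\to C'\|A(\tau)\|_{L^2}$. So the limit is a bounded functional on $L^2$, and the measure has a \emph{density} $f(\tau,x,\xi)\ge0$.

By (\ref{tight}), $\nu_h(\tau)\,d\tau$ converges to the $(\tau,\xi)$-marginal of $f$ without loss of mass. Thus $f(\tau)$ has mass $M$ for almost every $\tau$. The operator $e\cdot D$ commutes with $L$ on $I$, so $f$ is supported in $|\eta-\eta_0|\le\delta$. Near each endpoint of $I$, $L$ is a Fourier multiplier, so $\nu_h(\tau)$ is constant in $\tau$ there.

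For every test function $A$,
\[
\int_Ih^2\Tr\Big(\varrho_h\big(\Op_h(\partial_\tau A)+\tfrac{\ii}c[L,\Op_h(A)]\big)\Big)d\tau=0 .
\]
Insert (\ref{weyl}) and let $h\to0$, first after multiplying by $h$ and then directly. This gives
\begin{equation}\label{weak}
\int fX_\cH A=0\ \text{ for all }A,\qquad\qquad\int f\,\partial_\tau A=0\ \text{ if }X_\cH A=0 .
\end{equation}

\medskip
\noindent\emph{Step 2: the actions are conserved away from the separatrix.} For fixed $\tau$, the flow of $X_\cH$ preserves $\eta$. On the cylinder $(\varphi,z)$ it is the pendulum flow of $E$, up to the constant factor $|k|\eta m$. Up to a null set, the cylinder is the union of
\[
\cO_\pm=\{E>0,\ \pm(z-a)>0\},\qquad\cO_0=\{\min E<E<0\}.
\]
In each of these regions a level set of $E$ is a single periodic orbit. Define
\[
S(\tau,E)=\frac1{2\pi}\int_0^{2\pi}\big(E+\beta^2W(\varphi)\big)_+^{1/2}d\varphi,\qquad J_\pm=a\pm S,\qquad J_0=S .
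\]
The action $J_\sigma$ is smooth on $\cO_\sigma$, also in $\tau$. Since $S(\tau,0)=\beta$, the ranges of $J_+$, $J_-$, $J_0$ are
\[
\mathcal R_+(\tau)=(y_+,\infty),\qquad\mathcal R_-(\tau)=(-\infty,y_-),\qquad\mathcal R_0(\tau)=(0,\beta).
\]

At fixed $(\varphi,z)$ we have $\partial_\tau E=-2a'(z-a)-(\beta^2)'W$. Time along an orbit is proportional to $d\varphi/(E+\beta^2W)^{1/2}$. So the orbit average of $\partial_\tau E$ is $(\mp a'-S_\tau)/S_E$ in $\cO_\pm$, and $-S_\tau/S_E$ in $\cO_0$. In all three cases, $\partial_\tau J_\sigma$ has average zero on each orbit.

Let $Z$ and $I'\subset I$ be open intervals with $Z\subset\mathcal R_\sigma(\tau)$ for all $\tau\in I'$. Take $\zeta\in C_c^\infty(I')$, $\Phi\in C_c^\infty(Z)$, and $\chi_0\in C_c^\infty(0,\infty)$ equal to one on $|\eta-\eta_0|\le\delta$. Then
\[
A=\zeta(\tau)\chi_0(\eta)\Phi(J_\sigma)1_{\cO_\sigma}
\]
is a test function with $X_\cH A=0$. The term $\zeta\chi_0\Phi'(J_\sigma)\partial_\tau J_\sigma$ of $\partial_\tau A$ has zero orbit averages. Integrating it in the angle variable, we write it as $X_\cH A_1$ for a test function $A_1$. Now (\ref{weak}) gives $\int f\zeta'\Phi(J_\sigma)1_{\cO_\sigma}=0$.

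Let $\pi_\sigma(\tau)$ be the image under $J_\sigma$ of the measure $f(\tau)1_{\cO_\sigma}dx\,d\xi$. We have shown that its restriction to $Z$ is the same for almost all $\tau\in I'$. Using intervals with rational endpoints, we find a set $\mathcal S\subset I$ of full measure with two properties.
\begin{description}
\item[(a)] For $\tau<\tau'$ in $\mathcal S$, the measures $\pi_\sigma(\tau)$ and $\pi_\sigma(\tau')$ agree on any open interval that is contained in $\mathcal R_\sigma$ throughout $[\tau,\tau']$.
\item[(b)] For $\tau\in\mathcal S$, the masses of $\pi_+(\tau)$, $\pi_-(\tau)$, $\pi_0(\tau)$ add up to $M$.
\end{description}
Property (b) holds because $f$ is a density, so that the separatrix carries no mass.

\medskip
\noindent\emph{Step 3: crossing the separatrix.} Move $\tau_1$ and $\tau_2$ slightly, keeping (\ref{in}) and (\ref{out}), so that $\tau_1,\dots,\tau_4\in\mathcal S$. We apply (a) and (b) on five consecutive intervals.

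Near the left endpoint of $I$ we have $\beta=0$ and $J_+=z$, so $\pi_+(Z_0)=M$. Since $y_+$ increases, $\pi_+(\tau_1)(Z_0)=M$. Hence $\pi_-(\tau_1)=\pi_0(\tau_1)=0$.

On $[\tau_1,\tau_2]$ both ranges $\mathcal R_\pm$ shrink, by (C). So $\pi_\pm(\tau_2)$ is the restriction of $\pi_\pm(\tau_1)$ to $\mathcal R_\pm(\tau_2)$, and both vanish by (\ref{in}). The range $\mathcal R_0$ grows, so $\pi_0(\tau_2)$ vanishes on $(0,\beta(\tau_1))$. Therefore $\pi_0(\tau_2)$ gives mass $M$ to $[\beta(\tau_1),\beta(\tau_2))$.

On $[\tau_2,\tau_3]$ we have $\beta\ge\beta(\tau_2)$. So $\pi_0(\tau_3)=\pi_0(\tau_2)$ and $\pi_\pm(\tau_3)=0$.

On $[\tau_3,\tau_4]$ the ranges $\mathcal R_0$ and $\mathcal R_-$ shrink, and $\mathcal R_0(\tau_4)=(0,\beta(\tau_1))$. So $\pi_0(\tau_4)=\pi_-(\tau_4)=0$. The range $\mathcal R_+$ grows, so $\pi_+(\tau_4)$ vanishes on $(y_+(\tau_3),\infty)$. Therefore $\pi_+(\tau_4)$ gives mass $M$ to $(y_+(\tau_4),y_+(\tau_3)]$.

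After $\tau_4$ the range $\mathcal R_+$ keeps growing, so $\pi_+$ does not change. Near the right endpoint of $I$ we again have $J_+=z$. There $f$ is supported in the compact set in (\ref{out}), and the lemma follows from Step 1.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
By (\ref{cycle}), Lemma \ref{transfer} with $i=1$ moves a point $se_2$, $s>0$, to $s\cos\theta\,e_1$. With $i=2$ it moves that point to $s\cos^2\theta\,e_2$. Between the intervals $I_i+2\pi l$, the measure $\nu_h$ is constant.

Let $\mathcal B'=\{|\xi|<2\lambda\}$, which is a neighborhood of $\lambda e_2$. Choose neighborhoods backwards through the $2\ell$ intervals. We find a disc $\mathcal B\subset\{|\xi|\ge\frac12\}$ centered at $e_2$ for which $\nu_h(\tau_0+2\pi\ell)$ concentrates in $\mathcal B'$. That is,
\begin{equation}\label{HS}
h\,\big\|(1-1_{\mathcal B'}(hD))\,U(\tau_0+2\pi\ell,\tau_0)\,1_{\mathcal B}(hD)\big\|_{HS}\to0 .
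\end{equation}

Since $V_j\to0$, $0\le\varrho_h\le1$ and $h^2\Tr\varrho_h\le C$, we have, uniformly in $\tau$,
\[
h^2\|V*U(\tau,\tau_0)1_{\mathcal B}(hD)\|_{HS}^2=h^2\sum_jV_j^2\jb{\varrho_h(\tau)\phi_j,\phi_j}\to0 .
\]
By Duhamel's formula, (\ref{HS}) also holds for $U_V$. There are $\gtrsim h^{-2}$ frequencies $j$ with $hj\in\mathcal B$. So for small $h$, at least one of them has the property that $v=1_{\mathcal B'}(hD)U_V(\tau_0+2\pi\ell,\tau_0)\phi_j$ satisfies $\|v\|_0\ge\frac12$. Take $v_0=v/\|v\|_0$. By unitarity, the scalar product in the proposition equals $\|v\|_0$.
\end{proof}

\section{Proof of Theorem \ref{T1} and Theorem \ref{T2}}

\subsection{Proof of Theorem \ref{T1}}

In (\ref{dnls}) the field $b$ is real, and the Fourier multiplier $-\Delta+V*$ drops out of every $H^p$ energy estimate. So the classical local theory of quasilinear symmetric equations applies \cite{Ka}. For $p>1+d/2$ the equation is locally well posed in $H^p$, and a solution continues, with the regularity of its data, as long as its $H^p$ norm stays bounded. By continuous dependence, it is enough to show that a smooth solution with $\|\psi(0)\|_p\le\varepsilon$ and $\|\psi\|_p\le2\varepsilon$ between $0$ and $t$, where $|t|\le\varepsilon^{-r_*}$, satisfies $\|\psi(t)\|_p\le\frac32\varepsilon$.

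Take $r=r_*+2$, and let $I$ be given by Theorem \ref{T3}. The density of $P^>=P-P_3-\dots-P_r$ is again of the form (\ref{affine}). So $X_{P^>}=\tilde b\cdot\nabla\psi-\ii\tilde f$, with $\tilde b$ real, $\|\tilde b\|_p\lesssim\varepsilon^{r-1}$ and $\|\tilde f\|_p\lesssim\varepsilon^r$. Apply Lemma \ref{transport} to $\cN$ and Lemma \ref{est}(i) to the $I_n$. This gives $|dI[X_{P^>}]|\lesssim R^\nu\varepsilon^{r+1}$. Hence
\[
\Big|\frac d{dt}I(\psi)\Big|\lesssim R^\nu\big(R^{-p}\varepsilon^3+\varepsilon^{r+1}\big),\qquad\big|I(\psi)-\|\psi\|_p^2\big|\lesssim R^{-1}\varepsilon^2+R^\nu\varepsilon^3 .
\]
The exponent $\nu\ge1$ is now fixed, and it is independent of $p$. Choose
\[
R=\varepsilon^{-1/(2\nu)},\qquad p_*=2\nu r+d+2 .
\]
For $p\ge p_*$ we get $|\frac d{dt}I(\psi)|\lesssim\varepsilon^{r_*+5/2}$. Therefore
\[
\|\psi(t)\|_p^2\le\varepsilon^2\big(1+C\varepsilon^{1/(2\nu)}\big),
\]
which proves the theorem for small $\varepsilon$.\qed

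\subsection{Proof of Theorem \ref{T2}}

\noindent\emph{The equation.} Let $n$ run over the large powers of two, and write $\kappa_n$ for the number in (\ref{param}). Then $\kappa_{2n}/\kappa_n\to\frac12$. Take smooth cutoffs $\chi_1,\chi_2$ with values in $[0,1]$ such that $\chi_1=1$ on $[0,\frac18]$, $\chi_1=0$ on $[\frac14,\infty)$, ${\rm supp}\,\chi_2\subset(\frac34,\frac43)$ and $\chi_2(1)=1$. Extending $2\times2$ matrices by zero, define
\[
g(x,\psi)={\rm Id}+\chi_1(|\psi|)\begin{pmatrix}{\rm Re}\,\psi^q&{\rm Im}\,\psi^q\\ {\rm Im}\,\psi^q&-{\rm Re}\,\psi^q\end{pmatrix}-\sum_n\chi_2\Big(\frac{|\psi|^q}{\kappa_n}\Big)B_n(\arg\psi^q,x).
\]
The terms of the sum have disjoint supports. Each derivative of the $n$-th term is bounded by a power of $n$ times $e^{-2n}$. So the sum is smooth and vanishes to infinite order at $\psi=0$. If the first $n$ is large, then $g\ge\frac12{\rm Id}$.

\medskip
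\noindent\emph{The data.} Given a small $\varepsilon$, let $n$ be the first index with $\rho:=\kappa_n^{1/q}\le\varepsilon/2$. Then $\theta\gtrsim\varepsilon^q$. Let $\ell$ be the least integer greater than $\theta^{-2}\log(48K/\varepsilon)$. Since $\cos^2\theta\le e^{-\theta^2}$,
\begin{equation}\label{lam}
\lambda=\cos^{2\ell}\theta<\frac\varepsilon{48K}.
\end{equation}
Put $T_1=2\pi\ell/(qV_0)$, so that $|T_1|\le C\varepsilon^{-2q}\log(K/\varepsilon)$. The function
\[
\psi^0(t)=\rho\,e^{\ii\tau(t)/q},\qquad\tau(t)=\tau_0+2\pi\ell-qV_0t,
\]
solves (\ref{qnls}), and $\tau(T_1)=\tau_0$. Since $\nabla\psi^0=0$, the linearized equation at $\psi^0$ is
\begin{equation}\label{lin}
\ii v_t=-\dv\big(g(x,\psi^0(t))\nabla v\big)+V*v .
\end{equation}
Its propagator is unitary on $L^2(\T)$. On functions with spectrum in $\mathbb Zk+\mathbb Zk'$, and in the time $\tau$, it is the propagator $U_V$ of Section 6 with $c=-qV_0$.

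For small $h$, take $j$ and $v_0$ from Proposition \ref{linear}, and let $v$ solve (\ref{lin}) with $v(0)=v_0$. Then $|\jb{v(T_1),\phi_j}|\ge\frac12$ and $\|v_0\|_p\le(3\lambda/h)^p$. Set
\[
\psi(0)=\psi^0(0)+\delta v_0,\qquad\delta=\frac\varepsilon2\Big(\frac h{3\lambda}\Big)^p .
\]
Then $\|\psi(0)\|_p\le\varepsilon$.

\medskip
\noindent\emph{The growth.} Suppose that the smooth solution given by Lemma \ref{local} never reaches $\|\psi\|_p=K$ between $0$ and $T_1$. Then it exists up to $T_1$, with $\|\psi\|_p<K$. In the rest of the proof, constants may depend on everything except $h$.

The difference $w=\psi-\psi^0$ solves (\ref{lin}) with the source term
\[
Q=-\dv\big((g(x,\psi^0+w)-g(x,\psi^0))\nabla w\big)+\partial_{\bar\psi}g(x,\psi)\nabla w\cdot\nabla\bar w .
\]
Fix $d/2<s<p-2$. Use $\|\nabla w\|_{L^4}^2\le C\|w\|_{L^\infty}\|w\|_2$, and interpolate between $L^2$ and $H^p$. Since $\|w\|_p\le2K$, we get
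\[
\|Q\|_0\le C\|w\|_s\|w\|_2\le C\|w\|_0^{1+\gamma},\qquad\gamma=\frac{p-2-s}p>0 .
\]
Duhamel's formula gives $\|w(t)-\delta v(t)\|_0\le C|\int_0^t\|w\|_0^{1+\gamma}dt'|$. As $h\to0$ we have $\delta\to0$, while $T_1$ is fixed. A continuity argument therefore gives $\|w\|_0\le2\delta$ up to $T_1$, and
\[
\|w(T_1)-\delta v(T_1)\|_0\le C\delta^{1+\gamma}\le\delta/4 .
\]
So the $j$-th Fourier coefficient of $\psi(T_1)$ has modulus at least $\delta/4$. By (\ref{lam}),
\[
\|\psi(T_1)\|_p\ge\frac\delta4(2h)^{-p}=\frac\varepsilon8(6\lambda)^{-p}>K .
\]
This is a contradiction. Hence, for small $h$, $\|\psi(T)\|_p=K$ at some time $T$ between $0$ and $T_1$.\qed

\section{Appendix}

Local existence for quasilinear Hamiltonian Schr\"odinger equations on tori is due to Feola and Iandoli \cite{FI2}. Our coefficients depend on $x$, so we prove the smooth version that we need.

\begin{Lemma}\label{local}
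Let $p>2+d/2$. For smooth initial data, (\ref{qnls}) has a smooth local solution. It can be continued, in either direction of time, as long as $\|\psi\|_p$ stays bounded.
\end{Lemma}

\begin{proof}
Write (\ref{qnls}) as $\ii\psi_t=\cE(\psi)+V*\psi$. Then $d\cE(\psi)v=\mathcal Lv+c_0\bar v$, because the terms in $\nabla\bar v$ cancel by the symmetry of $g$. The operator $\mathcal L$ is the complex linear part of the Hessian of a real functional, so it is symmetric. Its principal symbol is $g\xi\cdot\xi$. Its coefficients and $c_0$ depend on at most two derivatives of $\psi$. Below, $C$ depends on an integer $k\ge1$ and on a bound for $\|\psi\|_p$, which controls $\psi$ and $V*\psi$ in $C^2$. In particular $\mathcal L\ge-C$.

For $0\le\sigma\le1$ consider $\psi_t=-(\ii+\sigma)\cE(\psi)-\ii V*\psi$. For $\sigma>0$ this is a strongly parabolic system. It has a smooth local solution, which continues while its Sobolev norms stay bounded \cite[Chapter 15]{Ta}. The function $\cE_k=\mathcal L^{k-1}\cE(\psi)$ satisfies
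\[
\partial_t\cE_k=-(\ii+\sigma)\mathcal L\cE_k+r_k,\qquad r_k=-\ii\mathcal L^k(V*\psi)+\mathcal L^{k-1}(c_0\bar\psi_t)+[\partial_t,\mathcal L^{k-1}]\cE(\psi).
\]
Substitute the equation for $\psi_t$. Then each term of $r_k$ is a smooth function of $(x,\psi)$ times a product of derivatives of $\psi$, $V*\psi$ and their conjugates. Each factor has order at most $2k$, and the total order is at most $2k+2$. The Gagliardo--Nirenberg inequalities, applied to the second derivatives, give $\|r_k\|_0\le C(1+\|\psi\|_{2k})$.

In the same way, $\cE_k$ equals the operator with symbol $(g\xi\cdot\xi)^k$ applied to $\psi$, up to an error of $L^2$ norm at most $C(1+\|\psi\|_{2k-1})$. By ellipticity, $1+\|\cE_k\|_0$ and $1+\|\psi\|_{2k}$ are comparable. Hence, uniformly in $\sigma$,
\[
\frac d{dt}\|\cE_k\|_0^2\le C(1+\|\cE_k\|_0^2).
\]
So on bounded time intervals, a bound for $\|\psi\|_p$ gives bounds for all Sobolev norms of $\psi$ and $\psi_t$. It follows that $\|\psi\|_p\le\|\psi(0)\|_p+1$ on an interval independent of $\sigma$. By compactness we obtain a smooth solution as $\sigma\to0$. The same estimate with $\sigma=0$ gives the continuation statement. For negative times, replace $\sigma$ by $-\sigma$.
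\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BBGI} D. Bambusi, J. Bernier, B. Gr\'ebert, R. Imekraz, Almost global existence for Hamiltonian PDEs on compact manifolds, arXiv:2502.17969.
\bibitem{BFM} D. Bambusi, R. Feola, R. Montalto, Almost global existence for some Hamiltonian PDEs with small Cauchy data on general tori, Comm. Math. Phys. 405 (2024).
\bibitem{BG} D. Bambusi, B. Gr\'ebert, Birkhoff normal form for partial differential equations with tame modulus, Duke Math. J. 135 (2006).
\bibitem{BLM} D. Bambusi, B. Langella, R. Montalto, Growth of Sobolev norms for unbounded perturbations of the Schr\"odinger equation on flat tori, J. Differential Equations 318 (2022).
\bibitem{BD} M. Berti, J.-M. Delort, Almost global solutions of capillary-gravity water waves equations on the circle, Springer, 2018.
\bibitem{BMM} M. Berti, A. Maspero, F. Murgante, Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence, Ann. PDE 10 (2024).
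\bibitem{Bo} J. Bourgain, Construction of approximative and almost periodic solutions of perturbed linear Schr\"odinger and wave equations, Geom. Funct. Anal. 6 (1996).
\bibitem{CGIS} Y. Cacchi\`o, F. Giuliani, F. Iandoli, R. Scandone, Long time strong Sobolev instability for quasilinear NLS, arXiv:2609.37593.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, Invent. Math. 181 (2010).
\bibitem{D1} J.-M. Delort, A quasi-linear Birkhoff normal forms method. Application to the quasi-linear Klein--Gordon equation on $\mathbb S^1$, Ast\'erisque 341 (2012).
\bibitem{D2} J.-M. Delort, Quasi-linear perturbations of Hamiltonian Klein--Gordon equations on spheres, Mem. Amer. Math. Soc. 234 (2015).
\bibitem{Do} R. Douady, Stabilit\'e ou instabilit\'e des points fixes elliptiques, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).
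\bibitem{FGI} R. Feola, B. Gr\'ebert, F. Iandoli, Long time solutions for quasilinear Hamiltonian perturbations of Schr\"odinger and Klein--Gordon equations on tori, Anal. PDE 16 (2023).
\bibitem{FI} R. Feola, F. Iandoli, Long time existence for fully nonlinear NLS with small Cauchy data on the circle, Ann. Sc. Norm. Super. Pisa 22 (2021).
\bibitem{FI2} R. Feola, F. Iandoli, Local well-posedness for the quasi-linear Hamiltonian Schr\"odinger equation on tori, J. Math. Pures Appl. 157 (2022).
\bibitem{FM} R. Feola, R. Montalto, Quadratic lifespan and growth of Sobolev norms for derivative Schr\"odinger equations on generic tori, J. Differential Equations 312 (2022).
\bibitem{FMM} R. Feola, R. Montalto, F. Murgante, Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves, arXiv:2604.20968.
\bibitem{FLP} A. Figalli, M. Ligab\`o, T. Paul, Semiclassical limit for mixed states with singular and rough potentials, Indiana Univ. Math. J. 61 (2012).
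\bibitem{GRT} V. Gelfreich, V. Rom-Kedar, D. Turaev, Fermi acceleration and adiabatic invariants for non-autonomous billiards, Chaos 22 (2012).
\bibitem{He} J. Henrard, Capture into resonance: an extension of the use of adiabatic invariants, Celestial Mech. 27 (1982).
\bibitem{IP} A. D. Ionescu, F. Pusateri, Long-time existence for multi-dimensional periodic water waves, Geom. Funct. Anal. 29 (2019).
\bibitem{Ka} T. Kato, Quasi-linear equations of evolution, with applications to partial differential equations, Lecture Notes in Math. 448, Springer, 1975.
\bibitem{LP} P.-L. Lions, T. Paul, Sur les mesures de Wigner, Rev. Mat. Iberoamericana 9 (1993).
\bibitem{Lo} P. Lochak, Canonical perturbation theory via simultaneous approximation, Russian Math. Surveys 47 (1992).
\bibitem{Ne} A. I. Neishtadt, Passage through a separatrix in a resonance problem with a slowly-varying parameter, J. Appl. Math. Mech. 39 (1975).
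\bibitem{Ta} M. E. Taylor, Partial differential equations III, Springer, 1996.
\bibitem{Tu} D. Turaev, Exponential energy growth due to slow parameter oscillations in quantum mechanical systems, Phys. Rev. E 93 (2016).
\bibitem{YZ} X. Yuan, J. Zhang, Long time stability of Hamiltonian partial differential equations, SIAM J. Math. Anal. 46 (2014).
\bibitem{Z} J. Zhang, Almost global solutions to two classes of 1-d Hamiltonian derivative nonlinear Schr\"odinger equations, arXiv preprint, February 2019.
\bibitem{Zw} M. Zworski, Semiclassical analysis, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
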